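\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Exm}{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathcal K}
\newcommand{\AC}{\widetilde{\mathcal C}}
\newcommand{\s}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1:}}

\title{Almost-Concordance in Every Free Homotopy Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the almost-concordance conjecture of Celoria and Friedl--Nagel--Orson--Powell: in a closed oriented $3$-manifold $Y\neq S^3$, every free homotopy class without a dual $2$-sphere contains infinitely many topological almost-concordance classes. We also prove that every knot in such a class is topologically concordant to infinitely many knots, no two of which are smoothly almost-concordant. This answers a question of Nagel--Orson--Park--Powell. Both hypotheses are necessary for both results.
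\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Throughout, $Y$ is a closed, connected, oriented, smooth $3$-manifold, and knots are smooth and oriented. Knots $K_0,K_1\subset Y$ are \emph{concordant} if $K_0\times\{0\}$ and $-K_1\times\{1\}$ bound a smooth oriented annulus in $Y\times[0,1]$. They are \emph{topologically concordant} if they bound a locally flat one. Following Celoria \cite{Ce}, we call them \emph{(topologically) almost-concordant} if $K_0\#J_0$ and $K_1\#J_1$ are (topologically) concordant for some knots $J_0,J_1\subset S^3$.

All of these relations preserve the free homotopy class. Write $\K_x(Y)$ for the set of knots in a free homotopy class $x$. Its quotients by smooth and by topological almost-concordance are denoted by
$$\AC_x(Y)\qquad\text{and}\qquad \AC^{top}_x(Y),$$
and the first of these sets surjects onto the second. We say that $x$ has a \emph{dual sphere} if some knot in $\K_x(Y)$ meets an embedded $2$-sphere transversely in exactly one point.

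\begin{Thm}\label{main1}
If $Y\neq S^3$ and $x$ has no dual sphere, then $\AC^{top}_x(Y)$ is infinite.
\end{Thm}

\noindent This is the Almost-Concordance Conjecture of Celoria \cite{Ce} and Friedl, Nagel, Orson and Powell \cite{FNOP}, in the form recorded in \cite{St}. Nagel, Orson, Park and Powell \cite{NOPP} asked for infinitely many smooth almost-concordance classes inside one topological class when $x$ is essential. The next theorem finds them inside every topological class.

\begin{Thm}\label{main2}
If $Y\neq S^3$ and $x$ has no dual sphere, then every $K\in\K_x(Y)$ is topologically concordant to infinitely many knots, no two of which are smoothly almost-concordant.
\end{Thm}

\noindent The excluded cases are covered by the concordance light bulb theorem \cite{Y,DNPR,FNOP}, so we get a complete answer.

\begin{Cor}\label{dichotomy}
Each of $\AC_x(Y)$ and $\AC_x^{top}(Y)$ has one element if $Y=S^3$ or $x$ has a dual sphere, and is infinite otherwise.
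\end{Cor}

\noindent For the trivial class, Yildiz \cite{Y} showed that $\AC_x(Y)$ is infinite by using an invariant of Schneiderman \cite{Sc}, and the topological statement is in \cite{FNOP}. Theorem~\ref{main1} was also known for Seifert fibres \cite{Mi}, for lens spaces \cite{NOPP}, for torsion classes that do not normally generate $\pi_1(Y)$ \cite{FNOP}, and under several homological conditions on $x$. Most recently, Stees \cite{St} proved it for aspherical $Y$ under hypotheses on the homology class of $x$, on centralizers, and on orderability. His paper lists the known cases, and records that even the infinitude of the set of concordance classes in $x$ was open in general. In the direction of Theorem~\ref{main2}, the paper \cite{NOPP} gives one infinite family of null-homotopic knots in each $Y\ne S^3$, and one pair of knots in each free homotopy class of a lens space.

We attach to a knot $K$ two branched covers of $Y$, such that one is an unbranched cover of the other. Local knots contribute proportionally to the two, so comparing them gives almost-concordance invariants. We compare signatures for Theorem~\ref{main1} and correction terms for Theorem~\ref{main2}. The absence of a dual sphere is used only in Section~\ref{covers}, to show that suitable branched covers exist.

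Several ingredients have earlier sources. Covering links are used for this problem in \cite{FNOP,NOPP}, and signature defects of $p$-group covers are used for link concordance by Cha \cite{Cha}. Realizing forms by surgery in a knot exterior belongs to the theory of Cappell and Shaneson \cite{CS}, and Brunnian modifications guided by group elements appear in \cite{St}. The cobordisms of Section~\ref{smooth} are modelled on those of Hedden--Kirk \cite{HK} and Hedden--Pinz\'on-Caicedo \cite{HP}.

\section{Dual Spheres and Finite Covers}\label{covers}

We use two consequences of geometrization and of the work of Agol and Wise. The fundamental group of a closed $3$-manifold $M$ is residually finite \cite{He}. It is also good in the sense of Serre (Wilton--Zalesskii and Cavendish; see \cite[(H.26)]{AFW}). In particular, every class in $H^2(\pi_1M;\F_p)$ restricts to zero on some subgroup of finite index.

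\begin{Prop}\label{dependent}
Suppose $x$ has no dual sphere, and let $p$ be a prime. There is a connected finite regular cover $Y_1\to Y$ such that, for every $K\in\K_x(Y)$, the components of the preimage of $K$ are linearly dependent in $H_1(Y_1;\F_p)$.
\end{Prop}

\noindent Homotopies lift, so it is enough to prove this for one $K$. For free fundamental groups, Wilton \cite{Wi} has related results which produce essential surfaces. Our argument adapts Whitehead's cut vertex lemma \cite{Wh}.

Let $S\subset Y$ be a finite, possibly empty, union of disjoint embedded spheres. A \emph{piece} is a component $Z$ of the result of cutting $Y$ along $S$. Let $Z^+$ be $Z$ with its boundary spheres capped off by balls. Call $S$ \emph{complete} if $\pi_2(Z^+)=0$ for every piece. Complete systems exist by the prime decomposition and the sphere theorem.

If $S$ is complete, then its components generate the image of $\pi_2(Y)$ in $H_2(Y)$. Indeed, the universal cover of $Y$ is a union of simply connected lifts of pieces. The second homology of each lift is generated by its boundary spheres, and the Mayer--Vietoris sequence gives the claim. Note also that the preimage of a complete system in a finite cover is complete.

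Choose a complete $S$ and a knot $K\in\K_x(Y)$ transverse to it so that $|K\cap S|$ is as small as possible. Suppose for now that $K\cap S\neq\emptyset$. For each piece $Z$, cone off the arcs of $K\cap Z$ to the centres of the capping balls. This gives a finite graph $\Gamma_Z\subset Z^+$ with one vertex for each capping ball. A vertex $v$ is one side of a sphere $S_v\subset S$, and the half-edges at $v$ correspond to the points of $K\cap S_v$. Let $\bar v$ be the other side of $S_v$; it may lie in another piece.

The graph $\Gamma_Z$ contains finitely many embedded circles. By residual finiteness, there is a finite regular cover $\widetilde Z^+\to Z^+$ in which such a circle lifts to a closed loop only if it is null-homotopic in $Z^+$. Let $\widetilde Z$ and $\widetilde\Gamma_Z$ be the preimages of $Z$ and $\Gamma_Z$. A \emph{cut vertex} of a graph is a vertex whose removal, as a point, disconnects the component containing it.

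\begin{Lem}\label{cut}
The graph $\widetilde\Gamma_Z$ has no cut vertex.
\end{Lem}

\begin{proof}
Suppose it has one. Consider the pairs $(w,U)$ in which $w$ is a cut vertex of a component $C$ of $\widetilde\Gamma_Z$ and $U$ is a component of $C\setminus\{w\}$. Choose a pair for which $U$ has the fewest edges, and put $\overline U=U\cup\{w\}$.

\step{The graph $\overline U$ embeds in $\Gamma_Z$}
First, $U$ contains no cut vertex $w'$. If it did, the connected set $C\setminus U$ would lie in one component of $C\setminus\{w'\}$, together with all the edges at $w$. Any other component would lie in $U$ and have fewer edges.

Now let $h\neq1$ be a deck transformation. The cut vertex $hw$ differs from $w$ and is not in $U$. So the connected set $\overline U$ misses $hw$, and hence it is either contained in $hU$ or disjoint from it. The first is impossible, since $hU$ contains no cut vertex. Thus $\overline U\cap h\overline U=\emptyset$.

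It follows that $\overline U$ projects homeomorphically to a connected subgraph $\Theta\subset\Gamma_Z$. By the choice of the cover, all loops in $\Theta$ are null-homotopic in $Z^+$. Let $v$ be the image of $w$, and let $r=|K\cap S_v|$. The graph $\Theta$ contains every half-edge at each of its vertices other than $v$. It contains $b$ of the $r$ half-edges at $v$, where $0<b<r$.

\step{Reducing $|K\cap S|$}
If $\bar v\notin\Theta$, put $\Theta'=\Theta$. If $\bar v\in\Theta$, let $\Theta'$ be $\Theta$ with $v$ and the open edges at $v$ removed; it is connected because $U$ is. In both cases $\Theta'$ contains exactly one of $v$ and $\bar v$. Let $r'$ be the number of half-edges that are based at vertices of $\Theta'$ but do not belong to $\Theta'$. Then $r'=r-b$ in the first case and $r'=b$ in the second, so $r'<r$.

Let $P\subset Z^+$ be a thin regular neighbourhood of a maximal tree of $\Theta'$ together with the capping balls at its vertices. Then $P$ is a ball. Since loops in $\Theta'$ are trivial in $\pi_1Z^+=\pi_1Z$, the arcs of $K$ given by the remaining edges of $\Theta'$ can be homotoped in $Z$, relative to their endpoints, into $P\cap Z$. After putting them in general position we have a knot in $\K_x(Y)$ which meets $S$ in the same points as $K$, and meets $\partial P$ in $r'$ points.

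The system $S\cup\partial P$ is complete, and one of its pieces is the punctured $3$-sphere $P\cap Z$. Exactly one side of $S_v$ faces this piece. Deleting $S_v$ therefore glues $P\cap Z$ to a different piece along a single sphere, which does not change that piece once it is capped off. So $(S\setminus S_v)\cup\partial P$ is complete. It meets the new knot in $|K\cap S|-r+r'$ points, contrary to minimality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{dependent}]
We first find a connected finite cover $Y_0\to Y$ and a nonzero formal $\F_p$-linear combination $z$ of the components of the preimage of $K$, such that $z$ has intersection number zero with every lift of every sphere of $S$. If $K\cap S=\emptyset$, take $Y_0=Y$ and $z=K$. Assume from now on that $K\cap S\ne\emptyset$.

\step{Weights on the pieces}
Coorient each sphere $S_0\subset S$, let $\epsilon(y)$ be the sign of a point $y\in K\cap S_0$, and put
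$$T(S_0)=\Big\{t\colon K\cap S_0\to\F_p \;\Big|\; \sum_y\epsilon(y)t(y)=0\Big\}.$$
Since $x$ has no dual sphere, some sphere meets $K$ at least twice. So some $T(S_0)$ is nonzero.

Orient the edges of $\widetilde\Gamma_Z$ by $K$, and view elements of $H_1(\widetilde\Gamma_Z;\F_p)$ as weights on the edges. For a vertex $w$ over $v$, reading off the weights at $w$ gives a linear map
$$H_1(\widetilde\Gamma_Z;\F_p)\longrightarrow T(S_v).$$
By Lemma~\ref{cut}, any two half-edges at $w$ lie on an embedded circle. So for any two points of $K\cap S_v$ the image contains a nonzero function supported on those points. Such functions span $T(S_v)$. Hence the map is onto, and all of its fibres have the same size.

\step{Gluing}
Take one copy of $\widetilde Z$ for each element of $H_1(\widetilde\Gamma_Z;\F_p)$, with its arcs weighted by that element. The disjoint union is a finite cover of $Z$. By taking several copies of each such union, we arrange that the covers of all the pieces have the same degree $n$. Over each side of $S_0$ there are now $n$ boundary spheres, and each $t\in T(S_0)$ occurs on exactly $n/|T(S_0)|$ of them.

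Match the spheres over the two sides so that the weights agree, and glue. The result is a finite cover of $Y$ in which the weights are constant along each component of the preimage of $K$, and are not all zero. Let $Y_0$ be a component of this cover which carries a nonzero weight. The weights define $z$.

\step{Killing the homology class}
The Poincar\'e dual of $z$ in $H^2(Y_0;\F_p)$ vanishes on spherical classes, because the preimage of $S$ is complete. By Hopf's exact sequence
$$H^2(\pi_1Y_0;\F_p)\to H^2(Y_0;\F_p)\to\operatorname{Hom}(\pi_2Y_0,\F_p),$$
it comes from $H^2(\pi_1Y_0;\F_p)$. By goodness it pulls back to zero in a connected finite cover $Y_1\to Y_0$, which we may take to be regular over $Y$. The pullback is Poincar\'e dual to the weighted preimage of $z$. This is the required linear relation.
\end{proof}

\section{Branched Covers, a Signature Invariant, and Proof of Theorem~\ref{main1}}

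From now on $Y\neq S^3$ and $x$ has no dual sphere. Put $\pi=\pi_1(Y)$, which is nontrivial by the Poincar\'e conjecture. We fix an odd prime $p$ and normal subgroups of finite index in $\pi$,
$$N_1\supset N_2=[N_1,N_1]N_1^p\supsetneq N_3,$$
such that the cover corresponding to $N_1$ satisfies the conclusion of Proposition~\ref{dependent}.

If $\pi$ is finite, choose $p$ not dividing $|\pi|$, and take $N_1=N_2=\pi$ and $N_3=1$. This works because $H_1(Y;\F_p)=0$. If $\pi$ is infinite, take $p=3$ and get $N_1$ from Proposition~\ref{dependent}. Then $N_2$ has finite index, so it is nontrivial, and residual finiteness provides $N_3$. Let $Y_i$ be the cover corresponding to $N_i$, and put $A=N_2/N_3$ and $q=|A|>1$.

Let $K\in\K_x(Y)$ have exterior $X_K$ and meridian $\mu$. Let $\Pi_i\subset\pi_1X_K$ be the preimage of $N_i$, and define
$$\Phi_K=[\Pi_1,\Pi_1]\Pi_1^p,\qquad \Phi_K'=\Phi_K\cap\Pi_3,\qquad G=\pi_1X_K/\Phi_K,\qquad G'=\pi_1X_K/\Phi'_K .$$
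Since $\Phi_K$ maps onto $N_2$, we have $\Phi_K/\Phi'_K\cong A$. Let $\Sigma(K)$ and $\Sigma'(K)$ be the covers of $Y$ branched along $K$ that correspond to $\Phi_K$ and $\Phi'_K$. Then
$$\Sigma'(K)\longrightarrow\Sigma(K)$$
is an unbranched regular $A$-cover, since it is the pullback of $Y_3\to Y_2$.

\begin{Lem}\label{order}
\begin{enumerate}
\item The meridian $\mu$ has order $p$ in $G$ and in $G'$.
\item Suppose $K,K'\in\K_x(Y)$, and $f\colon\pi_1X_{K'}\to\pi_1X_K$ is an epimorphism commuting with the maps to $\pi$. Then $\Phi_{K'}=f^{-1}(\Phi_K)$ and $\Phi'_{K'}=f^{-1}(\Phi'_K)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $L\subset Y_1$ be the preimage of $K$, with $c$ components. There is an exact sequence
$$H_2(Y_1;\F_p)\to\F_p^{\,c}\to H_1(Y_1\setminus L;\F_p)\to H_1(Y_1;\F_p)\to0,$$
whose third term is $\Pi_1/\Phi_K$. The first map records intersection numbers with the components of $L$, and the second sends the standard basis to their meridians. The first map is not onto, because the components are linearly dependent. So some conjugate of $\mu$ lies outside the normal subgroup $\Phi_K$. As $\mu^p\in\Phi'_K$, this proves (1).

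The rank of the first map depends only on $x$, and hence so does $|G|$. In (2) we have $\Phi_{K'}\subset f^{-1}(\Phi_K)$, and these subgroups have the same finite index. So they are equal. The second equality follows by intersecting with the preimage of $N_3$.
\end{proof}

We will use three operations on $K$. Each changes $K$ only inside a ball, and each comes with an epimorphism $f$ as in Lemma~\ref{order}(2) which restricts to the inclusion map on the unchanged part of the exterior. The lemma then identifies the new covers. For the last two operations, let $\eta\subset X_K$ be a knot which bounds an embedded disk in $Y$ and is null-homotopic in $X_K$. Frame $\eta$ by the disk. Its preimages in $\Sigma(K)$ and $\Sigma'(K)$ are framed links with $|G|$ and $q|G|$ components, and each component is null-homotopic.

\step{Local knotting}
For $K\#J$, the map $f$ abelianizes the group of $J$. Let $\Sigma_p(J)$ be the $p$-fold cyclic branched cover of $J\subset S^3$, and let $s=|G|/p$. Then
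\begin{equation}\label{local}
\Sigma(K\#J)=\Sigma(K)\,\#\,s\,\Sigma_p(J),\qquad \Sigma'(K\#J)=\Sigma'(K)\,\#\,qs\,\Sigma_p(J),
\end{equation}
and the $A$-cover is trivial over the new summands.

\step{Twisting}
Surgery on $\eta$ with framing $+1$ gives back $Y$, with a new knot $K'$ in it. The trace of the surgery on $X_K$ has fundamental group $\pi_1X_K$, and the inclusion of $X_{K'}$ into the trace gives $f$. So the covers of $K'$ are obtained from those of $K$ by $+1$ surgery on every lift of $\eta$, where $+1$ refers to the lifted framing.

\step{Infection}
To \emph{infect} a $3$-manifold along a framed knot by $J\subset S^3$, replace a tubular neighbourhood of the knot by the exterior of $J$. The meridian of $J$ is glued to the framing longitude, and the longitude of $J$ to the meridian. Infection along $\eta$ gives back $Y$, with a new knot $K(\eta,J)$. This knot is obtained by enclosing the strands of $K$ that pass through the disk in a tube, and tying the tube into the $0$-framed knot $J$. Collapsing the exterior of $J$ to a solid torus gives $f$. So the covers of $K(\eta,J)$ are obtained from those of $K$ by infection along every lift of $\eta$.

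\begin{Lem}\label{conc}
A topological concordance from $K_0$ to $K_1$ gives rational homology cobordisms $W$ from $\Sigma(K_0)$ to $\Sigma(K_1)$ and $W'$ from $\Sigma'(K_0)$ to $\Sigma'(K_1)$. They are covers of $Y\times[0,1]$ branched along the concordance, and $W'\to W$ is an $A$-cover extending the given ones. If the concordance is smooth, then so are $W$ and $W'$.
\end{Lem}

\begin{proof}
The concordance has a normal bundle \cite[\S9.3]{FQ}. Let $E$ be its exterior, and let $X$ be either $X_{K_0}$ or $X_{K_1}$. Let $(E_i,X_i)$ be the cover of $(E,X)$ corresponding to $N_i$. Since $E_i$ is the exterior of a link concordance in $Y_i\times[0,1]$, the Mayer--Vietoris sequence gives $H_*(E_i,X_i;\Z)=0$.

Define $\Phi_E,\Phi'_E\subset\pi_1E$ by the same formulas as for knots. Since $H_1(X_1;\F_p)\cong H_1(E_1;\F_p)$, the inclusion induces isomorphisms $G\cong\pi_1E/\Phi_E$ and $G'\cong\pi_1E/\Phi_E'$. So the corresponding covers of $E$ restrict to the right covers at both ends.

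These two covers are regular covers of $E_1$ and of $E_3$ respectively, and in each case the deck group $P$ is a finite $p$-group. The module $\F_p[P]$ has a finite filtration whose quotients are trivial modules. So both covers have zero $\F_p$-homology relative to either end. By finite generation the same holds over $\Q$. Filling in the branch locus with copies of $S^1\times D^2\times[0,1]$ does not change the relative homology, and gives $W$ and $W'$. The map $W'\to W$ is the pullback of $Y_3\to Y_2$.
\end{proof}

We recall the signature defect of a regular $A$-cover $M'\to M$ of closed oriented $3$-manifolds; compare \cite[\S14B]{Wa}. Since $\Omega_3(BA)$ is finite, some number $r>0$ of copies of the cover bound an $A$-cover $V'\to V$ of compact oriented $4$-manifolds. Put
$$\rho(M'\to M)=\tfrac1r\big(\sigma(V')-q\,\sigma(V)\big).$$
The signature is multiplicative in finite covers of closed topological $4$-manifolds \cite{Sch}. Together with Novikov additivity, this shows that $\rho$ is well defined. It also shows that if $W'\to W$ is an $A$-cover of a topological cobordism from $M_0$ to $M_1$, then
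\begin{equation}\label{defect}
\rho(M_1'\to M_1)-\rho(M_0'\to M_0)=\sigma(W')-q\,\sigma(W).
\end{equation}

\begin{Prop}\label{rho}
The number $\rho(K):=\rho\big(\Sigma'(K)\to\Sigma(K)\big)$ defines a map $\AC^{top}_x(Y)\to\Q$.
\end{Prop}

\begin{proof}
Rational homology cobordisms have signature zero. So concordance invariance follows from Lemma~\ref{conc} and \eqref{defect}. The defect is additive under connected sum and vanishes on trivial covers. So invariance under local knotting follows from \eqref{local}.
\end{proof}

The next lemma supplies the curve used in both main theorems. Linking numbers of null-homologous knots are defined in any closed oriented $3$-manifold, and the diagonal entries of a linking matrix are the framings.

\begin{Lem}\label{curve}
For every $K\in\K_x(Y)$ there is a knot $\eta\subset X_K$, bounding an embedded disk in $Y$ and null-homotopic in $X_K$, with the following properties.
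\begin{enumerate}
\item The linking matrix $\Lambda$ of its preimage in $\Sigma(K)$ is zero.
\item The linking matrix $\Lambda'$ of its preimage in $\Sigma'(K)$ has all diagonal entries equal to $-4$.
\end{enumerate}
\end{Lem}

\begin{proof}
Choose $g\in\Phi_K\setminus\Phi_K'$. Let $\gamma$ bound a thin disk $\Delta\subset X_K$, placed so that each of $K$ and $\gamma$ meets a cylinder $D^2\times[0,3]$ in one vertical strand. Let $\mu$ and $m$ be loops in $D^2$ around these two strands, where $\mu$ misses $\Delta$ and $m$ meets it once. Then
$$\pi_1(X_K\setminus\gamma)=\pi_1X_K*\langle m\rangle ,$$
and the first factor is represented by loops missing $\Delta$.

Start with a small unknot split from $K\cup\Delta$. Push out two fingers in the complement of $K\cup\Delta$, so that the unknot meets each of $D^2\times[0,1]$ and $D^2\times[2,3]$ in one vertical strand. Let the second finger travel around $g$ on its way. In the first of these cylinders, replace the new strand by one that braids around $K$ and $\gamma$ along $[\mu,m]=\mu m\mu^{-1}m^{-1}$. In the second, do the same with the inverse commutator. The resulting knot $\eta_0$ represents the conjugacy class of
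\begin{equation}\label{word}
[\mu,m]\;g\,[\mu,m]^{-1}g^{-1}.
\end{equation}
Both braids become trivial when either $K$ or $\gamma$ is erased. Therefore $\gamma\cup\eta_0$ is an unlink in $Y$, and $\eta_0$ bounds an embedded disk in $X_K$. The disks in $Y$ and in $X_K$ induce the same framing on $\eta_0$, namely the Seifert framing.

In either branched cover, the lifts of $\gamma$ bound disjoint disks, and so do the lifts of $\eta_0$. Each family thus has zero linking matrix. The linking numbers between the two families are found by counting intersections with the lifts of $\Delta$, which are indexed by $G$ or $G'$. Reading the four letters $m^{\pm1}$ in \eqref{word}, we see that for one lift of $\eta_0$ these numbers are, up to an overall sign, the coefficients of
$$\mu-1+g-g\mu=(1-g)(\mu-1)$$
in $\Z[G]$ or $\Z[G']$. The other lifts give translates of this element. In $\Z[G]$ the element is zero. In $G'$ the elements $1,g,\mu,g\mu$ are distinct, since $g\neq1$ in $G'$, while $g=1$ and $\mu\neq1$ in $G$. So the matrix $R$ of linking numbers between lifts of $\eta_0$ and lifts of $\gamma$ is zero in $\Sigma(K)$. In $\Sigma'(K)$, each row of $R$ has exactly four nonzero entries, all equal to $\pm1$.

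Now do $+1$ surgery on $\gamma$. This gives back $(Y,K)$ by a diffeomorphism which is the identity outside a ball around $\Delta$ in $X_K$. Let $\eta$ be the image of $\eta_0$. It is still null-homotopic in $X_K$. It also bounds a disk in $Y$ inducing the same framing, because $\gamma\cup\eta_0$ was an unlink. In each cover we have blown down all the lifts of $\gamma$, so the linking matrix of the lifts of $\eta$ is $-RR^T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Take any $K\in\K_x(Y)$, choose $\eta$ by Lemma~\ref{curve}, and let $K'$ be the result of twisting along $\eta$. Attach $+1$-framed $2$-handles along all the lifts of $\eta$. This gives cobordisms $W$ from $\Sigma(K)$ to $\Sigma(K')$ and $W'$ from $\Sigma'(K)$ to $\Sigma'(K')$, and $W'\to W$ is an $A$-cover.

Up to zero summands, the intersection forms are $I+\Lambda$ and $I+\Lambda'$. The first is the identity matrix of size $|G|$. The second has size $q|G|$ and diagonal entries $-3$, so it is not positive definite. By \eqref{defect},
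$$\rho(K')-\rho(K)=\sigma(I+\Lambda')-q|G|<0 .$$
Since $K'\in\K_x(Y)$, we can repeat the construction. So $\rho$ takes infinitely many values on $\K_x(Y)$, and the theorem follows from Proposition~\ref{rho}.
\end{proof}

\section{Proof of Theorem~\ref{main2}}\label{smooth}

Our covers may have positive first Betti number, so we use the twisted correction term $\underline d$ of Behrens and Golla. For a closed connected oriented $3$-manifold $M$ with a torsion spin$^c$ structure $\ft$, put
$$\delta(M,\ft)=4\underline d(M,\ft)+2b_1(M).$$

\begin{Thm}[{\cite[\S3, Theorem 4.1, Corollary 4.2]{BG}}]\label{bg}
The invariant $\delta$ is additive under connected sum, and equals $4d$ on rational homology spheres, where $d$ is the Ozsv\'ath--Szab\'o correction term. Let $(V,\s)$ be a smooth negative semidefinite spin$^c$ cobordism from $(M_0,\ft_0)$ to $(M_1,\ft_1)$. If $\ft_0$ and $\ft_1$ are torsion and $H_1(M_0;\Q)\to H_1(V;\Q)$ is injective, then
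$$c_1(\s)^2+b_2^-(V)\le\delta(M_1,\ft_1)-\delta(M_0,\ft_0).$$
In particular, $\delta$ is invariant under smooth spin$^c$ rational homology cobordism.
\end{Thm}

Fix a spin structure on $Y$. An odd cover of a circle pulls the bounding spin structure back to the bounding one. Since $p$ is odd, the pullback of our spin structure therefore extends over the branch locus. This gives spin structures $\s$ on $\Sigma(K)$ and $\s'$ on $\Sigma'(K)$. Define
$$\delta(K)=\delta(\Sigma'(K),\s')-q\,\delta(\Sigma(K),\s).$$

\begin{Prop}\label{delta}
The number $\delta(K)$ defines a map $\AC_x(Y)\to\Q$.
\end{Prop}

\begin{proof}
For the same reason, the spin structure of $Y\times[0,1]$ induces spin structures on the cobordisms of Lemma~\ref{conc}, which restrict to $\s$ and $\s'$ at the ends. So $\delta(K)$ is a smooth concordance invariant. In \eqref{local}, every summand $\Sigma_p(J)$ carries the spin structure lifted from $S^3$. By additivity, the contributions of these summands to $\delta(K\#J)$ cancel.
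\end{proof}

We need two consequences of Theorem~\ref{bg}. Let $\overline\delta(M)$ be the maximum of $\delta(M,\ft)$ over the finitely many torsion spin$^c$ structures on $M$.

\begin{Lem}\label{handles}
\begin{enumerate}
\item For every torsion $\ft$ we have $\delta(M,\ft)\ge-\overline\delta(-M)$.
\item Suppose $M^*$ is obtained from $M$ by surgery on a framed link with null-homologous components. If the linking matrix is diagonal with entries $e_i\le0$, then
$$\overline\delta(M)\le\overline\delta(M^*)+\sum_{e_i<0}(|e_i|-1).$$
\end{enumerate}
\end{Lem}

\begin{proof}
(1) The manifold $(M\setminus \operatorname{int}B^3)\times[0,1]$ has zero intersection form and boundary $M\#-M$, and $\ft$ induces a torsion spin$^c$ structure on it. Remove a $4$-ball and apply Theorem~\ref{bg}. This gives $\delta(M,\ft)+\delta(-M,\ft)\ge0$.

(2) Let $V$ be the trace of the surgery. Then $H_1(M)\cong H_1(V)$, and $H_2(V)$ is the direct sum of $H_2(M)$ and the free group on the capped-off Seifert surfaces $F_i$. So $V$ is negative semidefinite.

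A torsion $\ft$ on $M$ extends over $V$. Changing the extension by $H^2(V,M)$ changes the numbers $\langle c_1,F_i\rangle$ by arbitrary even integers, so we can arrange that $\langle c_1,F_i\rangle=e_i$. Then $c_1$ is rationally Poincar\'e dual to $\sum F_i$. Hence it is torsion on $M^*$, and $c_1^2=\sum e_i$. Now apply Theorem~\ref{bg}.
\end{proof}

Let $J_n$ be the connected sum of $n$ copies of the positive untwisted Whitehead double of the right-handed trefoil. It has Alexander polynomial one, so it is topologically slice \cite[Theorem 11.7B]{FQ}. It is unknotted by changing $n$ positive crossings, one in each clasp. By \cite[Proposition 6.1, Theorem B.1]{HKL}, its knot Floer complex agrees with that of $T_{2,2n+1}$ up to an acyclic summand. Hence
\begin{equation}\label{Jn}
d\big(S^3_{+1}(J_n)\big)=d\big(S^3_{+1}(T_{2,2n+1})\big)=-2\lceil n/2\rceil\le-n .
\end{equation}

\begin{Lem}\label{growth}
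Let $\eta_1\cup\dots\cup\eta_r\subset M$ be a framed link with null-homologous components and linking matrix $\Lambda$. Let $M_n$ be obtained by infection by $J_n$ along every component. There is a constant $C$ such that the following hold for all $n$ and all torsion $\ft$ on $M_n$.
\begin{enumerate}
\item If $\Lambda=0$, then $\delta(M_n,\ft)\ge-C$.
\item If $\Lambda_{11}=-4$, then $\delta(M_n,\ft)\le C-4n$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $m_i$ and $\ell_i$ be the meridian and the framing longitude on the torus $T_i$ around $\eta_i$. We use two standard facts. First, a null-homologous link in the complement of the $\eta_i$ stays null-homologous after infection, and keeps its linking numbers. To see this, replace the meridian disks of the $\eta_i$ in a Seifert surface by Seifert surfaces of $J_n$. Second, surgery on an essential curve in a separating torus, with the framing given by the torus, yields the connected sum of the Dehn fillings of the two sides along that curve.

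(1) Do surgery on the curves $\ell_i\subset T_i$ in $M_n$, with the torus framings. Their linking matrix is $\Lambda=0$. Each $\ell_i$ is a meridian of a copy of $J_n$, so the exteriors of $J_n$ are filled in to $3$-spheres. The result is thus the manifold $M^*$ obtained from $M$ by surgery on the given framed link, and it does not depend on $n$. By Lemma~\ref{handles}, applied with reversed orientations,
$$\delta(M_n,\ft)\ge-\overline\delta(-M_n)\ge-\overline\delta(-M^*).$$

(2) Let $M_n^1$ be obtained from $M$ by infection along $\eta_1$ only. A positive crossing is changed by $-1$ surgery on a crossing circle that has linking number zero with the knot. Do this at $n$ crossings in each of the exteriors of $J_n$ attached along $T_2,\dots,T_r$. The circles are null-homologous in these exteriors, and their linking matrix is $-I$. Each exterior becomes that of the unknot, with the same meridian and longitude, so the result is $M_n^1$. Lemma~\ref{handles}(2) gives $\overline\delta(M_n)\le\overline\delta(M_n^1)$.

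Next do surgery on $m_1+\ell_1\subset T_1$ in $M_n^1$, with the torus framing. This curve is null-homologous and its framing is $\Lambda_{11}+1=-3$. On the exterior of $J_n$ it has slope $+1$. So the result is $M^{**}\#S^3_{+1}(J_n)$, where $M^{**}$ is a Dehn surgery on $\eta_1\subset M$ that does not depend on $n$. By Lemma~\ref{handles}(2), additivity and \eqref{Jn},
$$\overline\delta(M_n^1)\le\overline\delta(M^{**})-4n+2 .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Given $K$, choose $\eta$ by Lemma~\ref{curve} and put $K_n=K(\eta,J_n)$. Since $J_n$ is topologically slice, the arc knotted as $J_n$ in a ball $B$ is concordant to the trivial arc, relative to its endpoints, by a locally flat disk in $B\times[0,1]$. This disk has a normal bundle, which carries the $0$-framing to the $0$-framing. Taking parallel copies of the disk, one for each strand of $K$ in the tube, gives a topological concordance from $K_n$ to $K$.

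The covers of $K_n$ are obtained from those of $K$ by infection by $J_n$ along the lifts of $\eta$. Apply Lemma~\ref{growth}(1) to $\Sigma(K)$ and Lemma~\ref{growth}(2) to $\Sigma'(K)$. For a constant $C$ independent of $n$, we get
$$\delta(K_n)=\delta(\Sigma'(K_n),\s')-q\,\delta(\Sigma(K_n),\s)\le (q+1)C-4n .$$
So $\delta$ takes distinct values on an infinite subsequence of the $K_n$. By Proposition~\ref{delta}, no two knots in this subsequence are smoothly almost-concordant.
\end{proof}

\section{The Remaining Classes and PL-Concordance}

In this section $Y$ and $x$ are again arbitrary.

\begin{proof}[Proof of Corollary~\ref{dichotomy}]
By Theorem~\ref{main1}, only the two excluded cases remain. In $S^3$, any two knots are almost-concordant because $K_0\#K_1=K_1\#K_0$.

Suppose $K_0\in\K_x(Y)$ meets a sphere $S_0$ transversely once. We recall the argument of \cite[Theorem 2]{Y}, which applies unchanged. Any $K\in\K_x(Y)$ is related to $K_0$ by isotopies and crossing changes. A crossing change is realized by one band move, at the cost of an extra meridian circle. So there is a connected planar cobordism from $K$ to the union of $K_0$ and some of its meridians. These meridians bound disjoint disks in $Y\setminus K_0$, made from parallel copies of $S_0$. Capping them off gives a smooth concordance from $K$ to $K_0$.
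\end{proof}

Smooth almost-concordance is the same relation as PL-concordance, in which the annulus may have cone points; see \cite{Ro} and \cite[\S3]{Y}. So Corollary~\ref{dichotomy} also counts the PL-concordance classes in every free homotopy class.

\begin{Exm}
A dual sphere is non-separating. So if $Y\neq S^3$ has no $S^1\times S^2$ summand, then Theorems~\ref{main1} and~\ref{main2} apply to every $x$. This includes all aspherical manifolds and all rational homology spheres other than $S^3$. In particular, every knot in the boundary of the Mazur manifold of \cite{Y} is topologically concordant to infinitely many knots that are pairwise not PL-concordant. In $S^1\times S^2$, the two theorems apply exactly when the winding number is not $\pm1$.
\end{Exm}

\end{document}
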